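\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[french,english]{babel}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbf E}
\newcommand{\Pb}{\mathbf P}
\newcommand{\un}{\mathbf 1}
\newcommand{\gr}{G_{k,n-k}(\R)}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{The Dedieu--Shub inequality for real matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\begin{minipage}{13cm}\footnotesize
\textsc{Abstract. ---}
For every invertible real matrix $A$, we show that the mean over $SO(n)$ of the
logarithm of the spectral radius of $UA$ is at least the mean of $\log\|Av\|$
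over the unit sphere. This answers, with the best constant, a question of Burns,
Pugh, Shub and Wilkinson. On $O(n)$, we also obtain the best constant for the sum
of the first two Lyapunov exponents and for the sum of the positive ones, and a
constant independent of the dimension for all partial sums. The proof rests on the
transitive action of $O(n)$ on real flags and on a reduction to products of
projective lines.
\par\bigskip
\selectlanguage{french}
\textsc{R\'esum\'e. ---}
Pour toute matrice r\'eelle inversible $A$, la moyenne sur $SO(n)$ du logarithme du
rayon spectral de $UA$ est au moins \'egale \`a la moyenne de $\log\|Av\|$ sur la
sph\`ere unit\'e. Ceci r\'epond, avec la meilleure constante, \`a une question de
Burns, Pugh, Shub et Wilkinson. Sur $O(n)$, nous obtenons aussi la meilleure
constante pour la somme des deux premiers exposants de Liapounov et pour celle des
exposants positifs, ainsi qu'une constante ind\'ependante de la dimension pour
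toutes les sommes partielles. La preuve repose sur l'action transitive de $O(n)$ sur
les drapeaux r\'eels et sur une r\'eduction \`a des produits de droites projectives.
\end{minipage}
\end{center}
\selectlanguage{english}

\section{Introduction}

Let $n\geq2$. For $X$ in $GL_n(\R)$, let $\rho_1(X)\geq\dots\geq\rho_n(X)$ be the
moduli of the eigenvalues of $X$. If $E$ belongs to the Grassmann manifold $\gr$ of
$k$-dimensional subspaces of $\R^n$, let $J_X(E)$ be the factor by which $X$
multiplies $k$-dimensional volumes on $E$. Compact groups, spheres and Grassmann
manifolds carry their invariant probability measures.

Two families of numbers are attached to a matrix $A$ in $GL_n(\R)$. Its
\textit{random exponents} $r_1\geq\dots\geq r_n$ are the Lyapunov exponents of the
products $U_NA\cdots U_1A$, where the $U_j$ are independent and uniform in $O(n)$,
or in $SO(n)$. They are given by (see \cite{Ne}, \cite{DS})
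\[
r_1+\dots+r_k=\int_{\gr}\log J_A(E)\,dE .
\]
Its \textit{mean exponents} are obtained by keeping the same $U$ at each step and
averaging afterwards:
\[
m_i=\int_{O(n)}\log\rho_i(UA)\,dU .
\]
A lower bound for the $m_i$ in terms of the $r_i$ gives information on
deterministic systems from their random counterparts. For the role of such bounds
in smooth dynamics, see \cite{BPSW} and \cite{LSSW}.

For complex matrices and the unitary group, Dedieu and Shub \cite{DS} proved that
$m_1+\dots+m_k\geq r_1+\dots+r_k$ for all $k$. Their argument uses the fact that
every complex matrix fixes a complete flag, which is false over $\R$. The real case
was raised in \cite{BPSW} and \cite{DS}. In particular, Burns, Pugh, Shub and
Wilkinson asked whether
\begin{equation}\label{question}
\int_{SO(n)}\log\rho_1(UA)\,dU\geq C_n\int_{S^{n-1}}\log\|Av\|\,dv
\end{equation}
holds on $SL_n(\R)$ with a positive constant $C_n$, possibly equal to $1$.

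For $n=2$ and $C_2=1$, the two sides are equal (\cite{DS}, \cite{AB}; see also
\cite{He}). Rivin \cite{Ri} showed that some positive constant is admissible in
each dimension. Armentano, Chinta, Sahi and Shub \cite{ACSS} treated all partial
sums on $O(n)$. For $|\det A|=1$, their theorem reads
$m_1+\dots+m_k\geq\binom nk^{-1}(r_1+\dots+r_k)$, which gives the constant $1/n$ for
the first exponent. To our knowledge, the constant $1$ has not been obtained in any
dimension $n\geq3$.

Our main result is the following.

\begin{theorem}\label{thUn}
For every $A$ in $GL_n(\R)$,
\[
\int_{SO(n)}\log\rho_1(UA)\,dU\geq\int_{S^{n-1}}\log\|Av\|\,dv .
\]
If $n\geq3$, equality holds if and only if $A$ is a scalar multiple of an
orthogonal matrix.
\end{theorem}

The constant $1$ cannot be improved. Indeed, for
$A=\diag(a^{n-1},a^{-1},\dots,a^{-1})$ with $a$ large, the left side is at most
$(n-1)\log a$ and the right side is at least $(n-1)\log a-O(1)$. On the full
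orthogonal group we can say more.

\begin{theorem}\label{thDeux}
Let $A$ be in $GL_n(\R)$, and let $U$ and $v$ be uniform in $O(n)$ and $S^{n-1}$.
\begin{enumerate}
\item[1.] For every $t>0$, $\Pb\bigl(\rho_1(UA)>t\bigr)\geq\Pb\bigl(\|Av\|>t\bigr)$.
\item[2.] If $k$ is $1$, $2$, $n-2$ or $n-1$, then
$m_1+\dots+m_k\geq r_1+\dots+r_k$. In particular, the Dedieu--Shub inequality holds
for all $k$ when $n\leq5$.
\item[3.] For every convex function $\varphi$ on $\R$,
\[
\int_{O(n)}\sum_{i=1}^n\varphi\bigl(\log\rho_i(UA)\bigr)\,dU
\geq\sum_{i=1}^n\varphi(r_i).
\]
\item[4.] If $|\det A|=1$, then $m_1+\dots+m_k\geq\frac12(r_1+\dots+r_k)$ for all $k$.
\end{enumerate}
\end{theorem}

With $\varphi(x)=x_+=\max(x,0)$, assertion 3 compares the sums of the positive
exponents, with the constant $1$. Assertion 4 replaces $\binom nk^{-1}$ by an
absolute constant. We do not prove that $1/2$ can be replaced by $1$ when
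$3\leq k\leq n-3$; the first case left open is $n=6$, $k=3$.

The scheme of the proof resembles that of Grivaux's computation of Tian's invariant of the
complex Grassmann manifold \cite{Gr}. There, a transitive group of isometries moves
the problem to chosen points, and Fubini's theorem along imbedded products of
projective lines reduces it to the case of $\P^1$. Here $O(n)$ moves a flag fixed
by $X$ to a standard one. If $X$ has $p$ pairs of non-real eigenvalues, this flag
has $p$ steps of dimension two, and its complete refinements form a copy of
$\bigl(\P^1(\R)\bigr)^p$ in the manifold of complete flags. An exact formula for
one projective line is then applied to each factor.

Several tools are classical. Integration over fixed flags is used in \cite{DS} and
\cite{ACSS}. Lemma \ref{schur} is the Jacobian of the real Schur decomposition
\cite{Ed}, which is applied to products of Gaussian matrices in \cite{FI}. Lemma
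\ref{droite} is a form of the computation of elliptic terms in Selberg's trace
formula \cite{Se}. The complex analogue of Proposition \ref{fubini} appears in
\cite{KK}. The main new point is Theorem \ref{rec}, an exact recursion on the
dimension for the law of the spectrum.

Section 2 expresses this law through the diagonal of the $QR$ decomposition. In
Section 3 we establish the recursion and deduce the two theorems from it.

\section{Basic properties of the real flag manifolds}

We give $O(n)$ the bi-invariant metric for which the entries below the diagonal are
orthonormal coordinates on antisymmetric matrices. Let $v_n$ be its volume, so that
$v_1=2$ and $v_2=4\pi$. Spaces of matrices carry the Lebesgue measure of their
entries. Every $X$ in $GL_n(\R)$ can be written uniquely as $UR$, with $U$
orthogonal and $R$ upper triangular with positive diagonal, and
\begin{equation}\label{QR}
\int g(X)\,dX=v_n\iint g(UR)\prod_{i=1}^nR_{ii}^{\,n-i}\,dR\,dU .
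\end{equation}
Note that $R_{11}\cdots R_{kk}=J_X(\R^k)$.

Let $d=(d_1,\dots,d_m)$ be a sequence of positive integers with sum $n$, and let
$K_d=O(d_1)\times\dots\times O(d_m)$. The manifold of flags of type $d$ is
$O(n)/K_d$, and its volume is $v_d=v_n/(v_{d_1}\cdots v_{d_m})$. The standard flag
is fixed by the space $\mathfrak p_d$ of block upper triangular matrices. For $P$
in $\mathfrak p_d$, we denote by $\chi_1,\dots,\chi_m$ the characteristic
polynomials of its diagonal blocks $P_1,\dots,P_m$.

\begin{lemma}\label{schur}
Let $g\geq0$ be a Borel function on $\mathfrak p_d$, invariant under conjugation by
$K_d$. Then
\[
\int\sum_{UK_d}g(U^{-1}XU)\,dX
=v_d\int_{\mathfrak p_d}g(P)\prod_{i<j}|\Res(\chi_i,\chi_j)|\,dP,
\]
where the sum runs over the flags $UK_d$ fixed by $X$.
\end{lemma}

\begin{proof}
We apply the area formula to the map $(U,P)\mapsto UPU^{-1}$ on
$O(n)\times_{K_d}\mathfrak p_d$. By transitivity, it is enough to find its Jacobian
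at $U=\mathrm{Id}$. The differential is the identity on $\mathfrak p_d$. Modulo
$\mathfrak p_d$, it sends $Z-{}^tZ$ to $ZP-PZ$, where $Z$ is strictly lower block
triangular. If the blocks $Z_{ij}$ are ordered by decreasing $i-j$, this last map is
block triangular, with diagonal blocks $Z_{ij}\mapsto Z_{ij}P_j-P_iZ_{ij}$. Their
determinants are $\pm\Res(\chi_i,\chi_j)$.
\end{proof}

We call a function $f\geq0$ \textit{invariant} if it is continuous with compact
support in $GL_n(\R)$, and if $f(UXV)=f(X)$ for all $U$, $V$ in $O(n)$. We then put
\[
F(x_1,\dots,x_n)=\int f\bigl(\diag(x_1,\dots,x_n)+Z\bigr)\,dZ,
\]
where $Z$ runs over the strictly upper triangular matrices.

For $a>b>0$, let $\nu_{a,b}$ be the positive measure on the half circle
$z=\sqrt{ab}\,e^{i\alpha}$, $0<\alpha<\pi$, defined by
\[
d\nu_{a,b}=\frac8\pi\,\frac{ab\,(a+b)\sin^2\alpha}{a^2+b^2-2ab\cos2\alpha}\,d\alpha .
\]

\begin{lemma}\label{droite}
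Let $n=2$, and let $f$ be invariant. Then $F$ is symmetric, and even in each
variable. Let $\mathcal E$ be the set of matrices $X$ having an eigenvalue $z(X)$ in
the open upper half plane. For every Borel function $\psi\geq0$,
\[
\frac1\pi\int_{\mathcal E}f(X)\,\psi\bigl(z(X)\bigr)\,dX
=\int_{a>b>0}F(a,b)\Bigl(\int\psi\,d\nu_{a,b}\Bigr)da\,db .
\]
\end{lemma}

\begin{proof}
The function $f$ depends only on $|\det X|$ and on the Euclidean norm of $X$, which
gives the first assertion. Write
\[
X=\frac12\begin{pmatrix}\tau+w_1&w_2-\sigma\\ w_2+\sigma&\tau-w_1\end{pmatrix},
\qquad D=\det X=\frac{\tau^2+\sigma^2-|w|^2}4 .
\]
Then $f(X)=h(D,|w|^2)$ for some function $h$, and
$F(a,b)=\int_\R h\bigl(ab,(a-b)^2+s^2\bigr)\,ds$. After integration over the
argument of $w$, the measure $dX$ becomes $\pi\,d\tau\,d\sigma\,dD$. The set
$\mathcal E$ is defined by $4D>\tau^2$; on it we put $e=\sqrt{4D-\tau^2}$. The left
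side of the formula is therefore
\[
\int_{4D>\tau^2}\psi\Bigl(\frac{\tau+ie}2\Bigr)
\Bigl(\int_{|\sigma|>e}h(D,\sigma^2-e^2)\,d\sigma\Bigr)d\tau\,dD .
\]
Since $\int_0^{2\pi}e\,(e^2+\varrho^2\cos^2\beta)^{-1}d\beta
=2\pi\,(e^2+\varrho^2)^{-1/2}$, polar coordinates give
\[
\int_{|\sigma|>e}h(D,\sigma^2-e^2)\,d\sigma
=\frac1\pi\int_{\R^2}h(D,u^2+s^2)\,\frac{e\,du\,ds}{e^2+u^2}
=\frac2\pi\int_0^\infty F(a,b)\,\frac{e\,du}{e^2+u^2},
\]
where $a>b>0$ are determined by $ab=D$ and $a-b=u$. Finally
$du\,dD=(a+b)\,da\,db$. For $\tau=2\sqrt{ab}\cos\alpha$ we have
$e=2\sqrt{ab}\sin\alpha$, $|d\tau|=e\,d\alpha$ and
$e^2+u^2=a^2+b^2-2ab\cos2\alpha$. The formula follows.
\end{proof}

\begin{lemma}\label{moments}
For integers $j>l\geq0$,
\[
\int\frac{z^j\bar z^{\,l}-\bar z^{\,j}z^l}{z-\bar z}\,d\nu_{a,b}=
\begin{cases}4\,b^ja^l&\text{if $j-l$ is odd,}\\ 0&\text{if $j-l$ is even.}\end{cases}
\]
\end{lemma}

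\begin{proof}
Summing a geometric series, we find
\[
d\nu_{a,b}=\frac{8b}\pi\,\sin\alpha\sum_{m\geq0}\Bigl(\frac ba\Bigr)^m
\sin\bigl((2m+1)\alpha\bigr)\,d\alpha .
\]
The integrand is $(ab)^{(j+l-1)/2}\sin\bigl((j-l)\alpha\bigr)/\sin\alpha$, and the
result follows from the orthogonality of sines.
\end{proof}

Let $S$ be a set of $n$ positive numbers. A \textit{configuration} $c$ on $S$
consists of:
\begin{itemize}
\item a family $M$ of disjoint pairs in $S$;
\item a point $z$ of the half circle of radius $\sqrt{ab}$ for each pair $\{a,b\}$
in $M$;
\item a sign $\varepsilon_a$ for each unpaired element $a$.
\end{itemize}
Its \textit{eigenvalues} are the $n$ numbers $z$, $\bar z$ and $\varepsilon_aa$.
Let $W(c)$ be the product of the distances $|\lambda-\lambda'|$ between its
eigenvalues, the factors $|z-\bar z|$ being omitted. For a function $\Phi$ of the
configuration, we set
\[
L_S[\Phi]=2^{-n}\sum_M\sum_\varepsilon\int\Phi(c)\,W(c)
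\prod_{\{a>b\}\in M}d\nu_{a,b} .
\]
This is a positive linear form. For $S=\emptyset$, it is the evaluation at the
empty configuration.

\begin{proposition}\label{fubini}
Let $f$ be invariant. Then $F$ is symmetric, and even in each variable. If $\Phi$
is a bounded Borel function of the spectrum, then
\[
\int f(X)\,\Phi(X)\,dX=v_n\int_{x_1>\dots>x_n>0}F(x)\,L_{\{x_1,\dots,x_n\}}[\Phi]\,dx .
\]
\end{proposition}

\begin{proof}
For any type $d$, let $f_d(P_1,\dots,P_m)$ be the integral of $f$ over the entries
above the diagonal blocks of $\mathfrak p_d$. Left and right multiplications by
$K_d$ preserve the Lebesgue measure of these entries, so $f_d$ is invariant in each
block. Taking one block of size two and using Lemma \ref{droite}, we see that $F$
is even, and unchanged by the transposition of two consecutive variables.

Almost every matrix has simple spectrum. Suppose that $X$ has $p$ pairs of non-real
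eigenvalues, and let $d=(2,\dots,2,1,\dots,1)$, with $p$ terms equal to $2$. Then
$X$ fixes exactly $p!\,(n-2p)!$ flags of type $d$ for which the blocks of size two
belong to $\mathcal E$. Moreover $v_d=v_n2^{-n}\pi^{-p}$, where $\pi^p$ is the
volume of the fibre $\bigl(\P^1(\R)\bigr)^p$ of the complete flags over a flag of
type $d$. By Lemma \ref{schur}, these matrices contribute
\[
\frac{v_n2^{-n}}{p!\,(n-2p)!}\,\frac1{\pi^p}
\int_{\mathcal E^p\times\R^{n-2p}}f_d\,\Phi\prod_{i<j}|\Res(\chi_i,\chi_j)| .
\]
The product of the resultants is $W$, and depends only on the eigenvalues. By
Fubini's theorem we may apply Lemma \ref{droite} to the $p$ blocks, one after the
other. Each step absorbs a factor $1/\pi$ and introduces a measure $\nu_{a,b}$, and
at the end $f_d$ has become $F$. Since $F$ is symmetric and even, the factorials
disappear when we forget the order of the pairs and that of the real eigenvalues.
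We get the terms of $L_S$ for which $M$ has $p$ elements. It remains to sum over $p$.
\end{proof}

\section{Some general results about the spectrum of an invariant matrix}

In this section, functions of a configuration are not allowed to depend on the
arguments of the non-real eigenvalues. We assume that the numbers $a$ and
$\sqrt{ab}$, for $a$ in $S$ and $\{a,b\}\subset S$, are all distinct; this holds
for almost every $S$. In the same way, the thresholds $t$, $\tau$, $\tau'$ used
below avoid the finitely many values at which a comparison would be an equality.

\subsection{A recursion on the dimension}

For a configuration $c$, a sign $\varepsilon$ and $\tau>0$, let
$\gamma_\varepsilon(\tau)$ be $1$ or $-1$ according as the number of real
eigenvalues with $\varepsilon\lambda>\tau$ is even or odd. For a real eigenvalue
$\lambda$, put $s(\lambda)=\gamma_{\sgn\lambda}(|\lambda|)$. On each half line,
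these signs alternate, starting with $+1$ at the outermost eigenvalue. Hence
\begin{equation}\label{alt}
\sum_{\varepsilon\lambda>\tau}s(\lambda)=\frac{1-\gamma_\varepsilon(\tau)}2 .
\end{equation}
Sums over $\lambda$ always run over the real eigenvalues.

Let $b$ be in $S$, and let $c$ be a configuration on $S\setminus\{b\}$. We obtain a
configuration $c^\varepsilon$ on $S$ by adding the eigenvalue $\varepsilon b$. If
$\lambda$ is a real eigenvalue of $c$ with $|\lambda|>b$, we obtain another one,
$c^\lambda$, by pairing $|\lambda|$ with $b$. Thus $\lambda$ is replaced by two
conjugate eigenvalues of modulus $\sqrt{b|\lambda|}$. We define
\[
(T_b\Phi)(c)=\frac12\sum_{\varepsilon=\pm}\gamma_\varepsilon(b)\,\Phi(c^\varepsilon)
+\sum_{|\lambda|>b}s(\lambda)\,\Phi(c^\lambda),
\]
where $\gamma_\varepsilon$ and $s$ refer to $c$. The operator $T_b$ is not positive,
but \eqref{alt} shows that $T_b1=1$.

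\begin{theorem}\label{rec}
If $S$ has $n\geq1$ elements, then
\[
L_S[\Phi]=\sum_{b\in S}b^{\,n-1}\,L_{S\setminus\{b\}}[T_b\Phi].
\]
\end{theorem}

\begin{proof}
Let $\chi$ be the monic polynomial whose roots are the eigenvalues of a
configuration on $S$. We multiply the integrand of $L_S[\Phi]$ by Lagrange's
identity
\[
1=\sum_{\chi(\zeta)=0}\frac{\zeta^{n-1}}{\chi'(\zeta)},
\]
and we examine the terms separately, keeping conjugate roots together.

(1) Let $\zeta=\varepsilon b$ be real. The configuration is $c^\varepsilon$, with
$c$ on $S\setminus\{b\}$, and $W(c^\varepsilon)=W(c)\,|\chi'(\zeta)|$. The quotient
$\chi'(\zeta)/\zeta^{n-1}$ is the product of the numbers $1-\zeta'/\zeta$ over the
other roots $\zeta'$, so its sign is $\gamma_\varepsilon(b)$. Therefore
\[
W(c^\varepsilon)\,\frac{\zeta^{n-1}}{\chi'(\zeta)}
=b^{\,n-1}\,\gamma_\varepsilon(b)\,W(c).
\]
As $2^{-n}=\frac12\,2^{-(n-1)}$, these terms give the first sum in $T_b\Phi$.

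(2) Let $z$, $\bar z$ be attached to a pair $a>b$. Let $c'$ be the remaining
configuration, on $S\setminus\{a,b\}$, and let $Q(\zeta)=\sum_{l\leq n-2}Q_l\zeta^l$
be its monic polynomial. The weight is $W(c')\,Q(z)Q(\bar z)$, and
$\chi'(z)=(z-\bar z)Q(z)$. The two roots therefore contribute
\[
W(c')\,\frac{z^{n-1}Q(\bar z)-\bar z^{\,n-1}Q(z)}{z-\bar z}.
\]
Since $\Phi$ does not depend on the argument of $z$, we can integrate with respect
to $\nu_{a,b}$. By Lemma \ref{moments}, the result is
\[
4\,b^{\,n-1}\,W(c')\sum_{l\equiv n\ (\mathrm{mod}\ 2)}Q_l\,a^l
=2\,b^{\,n-1}\,W(c')\sum_{\lambda=\pm a}a^{n-2}\,\frac{Q(\lambda)}{\lambda^{n-2}} .
\]
Let $c$ be the configuration on $S\setminus\{b\}$ obtained by adding the real
eigenvalue $\lambda$ to $c'$. Then $W(c)=W(c')\,|Q(\lambda)|$, and the sign of
$Q(\lambda)/\lambda^{n-2}$ is $s(\lambda)$. The last expression is thus
$2\,b^{\,n-1}\sum_{\lambda=\pm a}s(\lambda)\,W(c)$. This gives the second sum in
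$T_b\Phi$.
\end{proof}

Taking $\Phi=1$, we find by induction that
\[
L_S[1]=\sum_\xi\xi_1^{\,n-1}\xi_2^{\,n-2}\cdots\xi_{n-1},
\]
where $\xi=(\xi_1,\dots,\xi_n)$ runs over the orderings of $S$. We thus have two
probability laws attached to $S$: the law $L_S/L_S[1]$ on configurations, and the
law proportional to $\prod\xi_i^{\,n-i}$ on orderings. We write $\E_S$ and $\Pb_S$
for both. Theorem \ref{rec} and its iterate become
\begin{equation}\label{recprob}
\E_S\Phi=\E_S\,\E_{S\setminus\{\xi_1\}}\bigl[T_{\xi_1}\Phi\bigr]
=\E_S\,\E_{S\setminus\{\xi_1,\xi_2\}}\bigl[T_{\xi_2}T_{\xi_1}\Phi\bigr].
\end{equation}

\begin{proposition}\label{matrice}
Let $X=UR$ be a random matrix with an invariant probability density $f$, and let
$S=\{R_{11},\dots,R_{nn}\}$.
\begin{enumerate}
\item[1.] Given $S$, the ordering $(R_{11},\dots,R_{nn})$ has the law of $\xi$.
\item[2.] If $\Phi$ is a bounded Borel function of the real eigenvalues and of the
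moduli of the other ones, then $\E\,\Phi(X)=\E\,\E_S\Phi$.
\item[3.] Let $R'$ be obtained from $R$ by deleting the first row and column. Let
$Y=U'R'$, where $U'$ is uniform in $O(n-1)$ and independent of $X$. Then
$\E\,\Phi(X)=\E\,(T_{R_{11}}\Phi)(Y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{QR}, the diagonal of $R$ has density $v_nF(x)\prod x_i^{\,n-i}$. Since
$F$ is symmetric, assertion 1 holds, and $S$ has density $v_nF\,L_S[1]$. Assertion 2
is then Proposition \ref{fubini}.

Again by \eqref{QR}, the couple $(R_{11},Y)$ has density
$(v_n/v_{n-1})\,b^{\,n-1}f_b(Y)$, where
\[
f_b(Y)=\int_{\R^{n-1}}f\begin{pmatrix}b&w\\0&Y\end{pmatrix}dw .
\]
The function $f_b$ is invariant, and its transform is $F(b,\cdot)$. Proposition
\ref{fubini} in dimension $n-1$ gives
\[
\E\,(T_{R_{11}}\Phi)(Y)=v_n\int_{x_1>\dots>x_n>0}F(x)
\sum_{b\in S}b^{\,n-1}L_{S\setminus\{b\}}[T_b\Phi]\,dx,
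\]
with $S=\{x_1,\dots,x_n\}$. We conclude by Theorem \ref{rec}.
\end{proof}

\subsection{The number of eigenvalues outside a circle}

We put $\theta=(\gamma_++\gamma_-)/2$ and $\eta=(\gamma_+-\gamma_-)/2$. If the number
of eigenvalues of modulus larger than $\tau$ is even, then $\theta(\tau)=\pm1$ and
$\eta(\tau)=0$. If it is odd, then $\theta(\tau)=0$ and $\eta(\tau)=\pm1$. We allow
$\tau=\infty$, with $\theta(\infty)=1$. Define
\[
H_\tau(\tau')=\begin{cases}\eta(\tau)\,\eta(\tau')&\text{if }\tau'\geq\tau,\\
1-\theta(\tau)\,\theta(\tau')&\text{if }\tau'\leq\tau.\end{cases}
\]
The two expressions agree for $\tau'=\tau$.

\begin{lemma}\label{compte}
One has $T_b[\theta(\tau)]=\un_{b<\tau}$. Moreover, fix $t\leq\tau$, let $N$ be the
number of eigenvalues of modulus larger than $t$, and let $g$ be a function on the
integers. If $b>t$, then $T_b[\theta(\tau)g(N)]=\un_{b<\tau}\,g(N+1)$. If $b<t$, then
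\begin{align*}
T_b[\theta(\tau)g(N)]=g(N)&+\bigl(g(N+1)-g(N-1)\bigr)H_\tau(t^2/b)\\
&-\bigl(g(N)-g(N-1)\bigr)H_\tau(t).
\end{align*}
\end{lemma}

\begin{proof}
On $c^\lambda$, the function $\theta(\tau)$ takes the value $\theta(\tau)$ if
$|\lambda|<\tau$, and the value $-\sgn(\lambda)\,\eta(\tau)$ if $|\lambda|>\tau$,
these values being computed on $c$. From \eqref{alt} we get, for $\tau'\geq b$,
\begin{equation}\label{somme}
\sum_{|\lambda|>\tau'}s(\lambda)\,\theta(\tau)(c^\lambda)=H_\tau(\tau').
\end{equation}
Indeed, the sum is $\eta(\tau)\eta(\tau')$ for $\tau'\geq\tau$, and it is
$\eta(\tau)^2+\theta(\tau)\bigl(\theta(\tau)-\theta(\tau')\bigr)$ for
$\tau'\leq\tau$. The terms $c^\pm$ of $T_b[\theta(\tau)]$ contribute
$\theta(b)\theta(\tau)$ if $b<\tau$, and $-\eta(b)\eta(\tau)$ if $b>\tau$. Adding
$H_\tau(b)$, we obtain the first formula.

If $b>t$, all the configurations $c^\pm$ and $c^\lambda$ have $N+1$ eigenvalues of
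modulus larger than $t$, whence the second formula. If $b<t$, this number remains
$N$, with two exceptions. It is $N+1$ for $c^\lambda$ when $|\lambda|>t^2/b$, and
$N-1$ for $c^\lambda$ when $t<|\lambda|<t^2/b$. The third formula follows from the
first one and from \eqref{somme}.
\end{proof}

\subsection{The law of the pairs}

\begin{proposition}\label{paires}
For $a>b$ in $S$,
\[
\Pb_S\bigl(\{a,b\}\in M\bigr)=\sum_{i=1}^{n-1}\Pb_S(\xi_i=b,\ \xi_{i+1}=a).
\]
\end{proposition}

\begin{proof}
Let $\sigma_a$ be $s(\varepsilon_aa)$ if $a$ is unpaired, and $0$ otherwise. By
\eqref{alt}, $\sum_{a>\tau}\sigma_a=1-\theta(\tau)$. By Lemma \ref{compte} and
\eqref{recprob}, the mean of this sum is $\Pb_S(\xi_1>\tau)$. Hence
$\E_S\,\sigma_a=\Pb_S(\xi_1=a)$, for every set $S$.

Let $\Phi$ be the indicator function of $\{a,b\}\in M$. Then $T_a\Phi=0$ and
$T_b\Phi=\sigma_a$. For any other element $x$ we have $T_x\Phi=\Phi$, because
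$T_x1=1$. Given $\xi_1$, the sequence $(\xi_2,\dots,\xi_n)$ is the random ordering
of $S\setminus\{\xi_1\}$. The result now follows from \eqref{recprob}, by induction
on $n$.
\end{proof}

\begin{lemma}\label{melange}
Let $S^+$ consist of the $p$ largest elements of $S$, and $S^-$ of the $q$ smallest
ones, with $p+q\leq n$. The mean number of pairs of $M$ joining $S^+$ to $S^-$ is
at most $pq/n$.
\end{lemma}

\begin{proof}
For $i\neq l$, put $u(i,l)=\Pb_S(\xi_i\in S^+,\ \xi_l\in S^-)$, and let
$d_i=u(i+1,i)$. By Proposition \ref{paires}, we have to bound $\sum d_i$. If we
exchange two terms of an ordering so that the larger one comes first, the
probability increases. In particular $u(i,i+1)\geq d_i$. We claim that
\begin{equation}\label{echange}
u(i,l+1)+u(l+1,i)\geq d_i+d_l\qquad(1\leq i<l\leq n-1).
\end{equation}

(1) Suppose that $l\geq i+2$. Two exchanges give
$u(i,l+1)\geq u(i+1,l+1)\geq u(i+1,l)$. Now fix the unordered sets
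$\{\xi_{i+1},\xi_{l+1}\}$ and $\{\xi_i,\xi_l\}$, and all the other terms. The orders
in these two sets are then independent. The variables
\[
\un_{S^+}(\xi_{i+1})-\un_{S^+}(\xi_{l+1})\quad\text{and}\quad
\un_{S^-}(\xi_l)-\un_{S^-}(\xi_i)
\]
have nonnegative conditional means, so their product has a nonnegative mean. This
says that $u(i+1,l)+u(l+1,i)\geq d_i+d_l$, which proves \eqref{echange}.

(2) Suppose that $l=i+1$. Fix the set $\{\xi_i,\xi_{i+1},\xi_{i+2}\}$ and the other
terms. Up to a positive factor, the difference of the two sides of \eqref{echange}
is the sum of
\[
\delta(a,x,b)=a^2x+b^2x-ab^2-bx^2=(a-x)(ax+x^2-b^2)+x^2(x-b)
\]
over the labellings $(a,x,b)$ of this set with $a\in S^+$ and $b\in S^-$. If $x$ is
neither in $S^+$ nor in $S^-$, then $a>x>b$ and $\delta\geq0$. Otherwise there are
two labellings, whose total is one of the nonnegative numbers
\begin{align*}
\delta(a,a',b)+\delta(a',a,b)&=a^2(a'-b)+a'^2(a-b),\\
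\delta(a,b',b)+\delta(a,b,b')&=ab\,(a-b)+ab'(a-b').
\end{align*}

Having proved \eqref{echange}, we add up and obtain
\[
pq=\sum_{i\neq l}u(i,l)\geq2\sum_id_i+\sum_{i<l}(d_i+d_l)=n\sum_id_i .\qedhere
\]
\end{proof}

\subsection{Mean exponents and integrals on $\gr$}

Fix $A$ in $GL_n(\R)$, and let $X=UAV$, with $U$ and $V$ independent and uniform in
$O(n)$. The spectrum of $X$ is that of $VUA$, and the triangular factor $R$ of $X$
is that of $AV$. Hence $\E\log\rho_i(X)=m_i$ and $\E\log R_{ii}=r_i$, and $R_{11}$
has the law of $\|Av\|$.

The law of $X$ has no density, so we approximate it. Let $B_j$ be independent of
$U$ and $V$, with a continuous density whose compact support shrinks to $\{A\}$.
Then $UB_jV$ has an invariant density and converges to $X$. The functions $\rho_i$,
$\sgn\det$ and $R$ are continuous on $GL_n(\R)$. Equalities of laws and inequalities
between means of continuous functions of them therefore pass to the limit. In the
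proofs below, we may thus assume that $X$ has an invariant density and use
Proposition \ref{matrice}.

\subsubsection{The spectral radius}

We use the matrix $Y$ of Proposition \ref{matrice}, with the convention
$\rho_2(Y)=0$ if $n=2$.

\begin{proposition}\label{rayon}
\begin{enumerate}
\item[1.] The spectral radius $\rho_1(X)$ has the same law as
\[
\max\Bigl(R_{11},\ \sqrt{R_{11}\,\rho_1(Y)},\ \rho_2(Y)\Bigr).
\]
\item[2.] Let $y=\log R_{11}$ and $z_i=\log\rho_i(Y)$. For $\kappa=\pm1$,
\[
\E\bigl[(1+\kappa\sgn\det X)\log\rho_1(X)\bigr]\geq\E\,y+\E\,(2z_2-z_1-y)_+ .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
1. Let $\Phi$ be the indicator function of $\rho_1<t$. Then $T_b\Phi=0$ for $b>t$.
Let $b<t$, and let $N$ be as in Lemma \ref{compte}. If $N=0$, then $T_b\Phi=1$. If
$N\geq2$, then $T_b\Phi=0$. If $N=1$, the eigenvalue $\lambda$ of largest modulus is
real and $s(\lambda)=1$, and only $c^\lambda$ can contribute; thus $T_b\Phi$ is the
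indicator function of $b|\lambda|<t^2$. In all cases,
\begin{equation}\label{indic}
T_b\Phi=\un\bigl\{\max\bigl(b,\sqrt{b\rho_1},\rho_2\bigr)<t\bigr\},
\end{equation}
and we apply Proposition \ref{matrice}.

2. Let $D$ be the sign of the product of the eigenvalues. We have
$D(c^\varepsilon)=\varepsilon D(c)$ and $D(c^\lambda)=\sgn(\lambda)D(c)$, so
$T_bD=0$ by \eqref{alt}. Let $\Phi=(1+\kappa D)\log\rho_1$. Write $y=\log b$ and
$z_i=\log\rho_i(c)$. On the configurations $c^\pm$ and $c^\lambda$, the function
$\log\rho_1$ equals $\max(y,z_1)$, with one possible exception. It occurs when $c$
has a real eigenvalue $\lambda$ with $\log|\lambda|=z_1>y$.

If there is no such $\lambda$, then $z_1<y$ or $z_1=z_2$, and
\[
T_b\Phi=\max(y,z_1)=y+(2z_2-z_1-y)_+ .
\]
Otherwise $s(\lambda)=1$, and $\log\rho_1(c^\lambda)$ is the maximum of $z_2$ and
$(y+z_1)/2$. Since $1+\kappa D\leq2$, we get
\begin{align*}
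T_b\Phi&=z_1-\bigl(1+\kappa D(c^\lambda)\bigr)\min\Bigl(z_1-z_2,\frac{z_1-y}2\Bigr)\\
&\geq\max(2z_2-z_1,\,y)=y+(2z_2-z_1-y)_+ .
\end{align*}
Proposition \ref{matrice} gives the result.
\end{proof}

Assertion 1 of Theorem \ref{thDeux} follows from the first part, and so does
assertion 2 for $k=1$.

\begin{proof}[Proof of Theorem \ref{thUn}]
Take $X=UAV$ and $\kappa=\sgn\det A$. Then $1+\kappa\sgn\det X=1+\det(VU)$, which is
the density of the Haar measure of $SO(n)$ with respect to that of $O(n)$. The
second part of Proposition \ref{rayon} gives
\[
\int_{SO(n)}\log\rho_1(UA)\,dU-\int_{S^{n-1}}\log\|Av\|\,dv
\geq\E\,(2z_2-z_1-y)_+\geq0 .
\]

If $A$ is a multiple of an orthogonal matrix, the two integrals are clearly equal.
Suppose now that $n\geq3$, and that the singular values $s_1\leq\dots\leq s_n$ of
$A$ are not all equal. The quantity $2z_2-z_1-y$ is a continuous function of
$(V,U')$ in $O(n)\times O(n-1)$. Choose $V$ such that $R=\diag(s_1,\dots,s_n)$, and
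let $U'$ be the matrix of a cycle of length $n-1$. Then
$Y^{n-1}=s_2\cdots s_n\,\mathrm{Id}$, so that
\[
z_1=z_2=\frac{\log(s_2\cdots s_n)}{n-1}>\log s_1=y .
\]
Thus $2z_2-z_1-y$ is positive on a nonempty open set, and the inequality is strict.
\end{proof}

\subsubsection{The sum of the first two exponents}

Fix $t>0$, and let $N$ be as in Lemma \ref{compte}. For distinct positive numbers
$b_1$, $b_2$, we put
\[
\beta(t)=\begin{cases}2\cdot\un_{b_1b_2<t^2}&\text{if }b_1<b_2,\\
\un_{b_1<t}+\un_{b_2<t}&\text{if }b_1>b_2.\end{cases}
\]

\begin{lemma}\label{deux}
One has $T_{b_2}T_{b_1}\bigl[(2-N)_+\bigr]\leq\beta(t)$.
\end{lemma}

\begin{proof}
If $b_1>t$, then $T_{b_1}[(2-N)_+]=\un_{N=0}$. By \eqref{indic}, the image of this
function by $T_{b_2}$ is at most $\un_{b_2<t}$, which is $\beta(t)$ in this case.

Suppose that $b_1<t$, and put $\tau=t^2/b_1$. We apply Lemma \ref{compte} with the
factor $\theta(\infty)=1$. Recalling that $\theta(t)=0$ for odd $N$, we find
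\[
T_{b_1}\bigl[(2-N)_+\bigr]=\theta(\tau)\,g(N)-\theta(t)\,\un_{N=2},
\]
where $g(0)=g(1)=2$, $g(2)=1$, and $g(N)=0$ for $N\geq3$. If $b_2>t$, the image of
this function by $T_{b_2}$ is $\un_{b_2<\tau}\,g(N+1)\leq\beta(t)$.

There remains the case where $b_1$ and $b_2$ are both smaller than $t$, and
$\beta(t)=2$. Put $H=H_\tau(t^2/b_2)$ and $K=H_t(t^2/b_2)$. Note that $H_t(t)$ and
$H_\tau(t)$ are equal to $1$ for odd $N$, and that $H_t(t)=0$ for even $N$. Lemma
\ref{compte} gives the following values.
\[
\begin{array}{c|ccccc}
N&0&1&2&3&\geq4\\ \hline
T_{b_2}T_{b_1}[(2-N)_+]&2&2-H-K&H_\tau(t)-2H&K-H&0
\end{array}
\]
We always have $H\geq-1$, $K\leq1$ and $H_\tau(t)\leq2$. If $N\leq2$, then $H$ and
$K$ are nonnegative. Indeed, a product $\eta(\tau_1)\eta(\tau_2)$ with
$\tau_1,\tau_2\geq t$ vanishes unless exactly one eigenvalue lies outside each of
the two circles. It is then the same eigenvalue, and the product is $1$. Hence all
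the values in the table are at most $2$.
\end{proof}

Let $\Lambda$ be larger than all the elements of $S$. Then
\[
\int_0^\Lambda(2-N)_+\,\frac{dt}t=\log\frac{\Lambda^2}{\rho_1\rho_2},\qquad
\int_0^\Lambda\beta(t)\,\frac{dt}t=\log\frac{\Lambda^2}{b_1b_2}.
\]
By \eqref{recprob} and Lemma \ref{deux},
$\E_S\log(\rho_1\rho_2)\geq\E_S\log(\xi_1\xi_2)$. Averaging over $S$, we obtain
$m_1+m_2\geq r_1+r_2$.

The cases $k=n-1$ and $k=n-2$ follow by duality. Let $A^*={}^tA^{-1}$. Then
$(UA)^*=UA^*$ and $J_A(E)=|\det A|\,J_{A^*}(E^\perp)$. Consequently
$m_i(A^*)=-m_{n+1-i}(A)$ and $r_i(A^*)=-r_{n+1-i}(A)$. Both families have sum
$\log|\det A|$, so the inequality of order $k$ for $A^*$ is the inequality of order
$n-k$ for $A$. This proves assertion 2 of Theorem \ref{thDeux}.

\subsubsection{Convex functions of the exponents}

Let $t$ be a real number and $y_i=\log\xi_i$. When two real eigenvalues with
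logarithmic moduli $y<y'$ are replaced by a conjugate pair with logarithmic modulus
$(y+y')/2$, the sum $\sum(\log\rho_i-t)_+$ decreases by $\min(t-y,\,y'-t)_+$. This
last quantity vanishes if $y>y'$. Proposition \ref{paires} therefore yields
\[
\E_S\sum_{i=1}^n(\log\rho_i-t)_+
=\E_S\Bigl[\sum_{i=1}^n(y_i-t)_+-\sum_{i=1}^{n-1}\min(t-y_i,\,y_{i+1}-t)_+\Bigr].
\]
Let $0\leq k\leq n$. In the last sum, we bound the term of index $i$ by $(t-y_i)_+$
if $i\leq k$, and by $(y_{i+1}-t)_+$ if $i>k$. The bracket is then at least
$\sum_{i\leq k}(y_i-t)$. After averaging over $S$ and passing to the limit,
\[
\int_{O(n)}\sum_{i=1}^n\bigl(\log\rho_i(UA)-t\bigr)_+\,dU\geq\sum_{i\leq k}(r_i-t).
\]
We choose for $k$ the number of the $r_i$ larger than $t$, and get assertion 3 for
$\varphi(x)=(x-t)_+$. For affine $\varphi$, both sides of assertion 3 are equal. On
a compact interval, a convex function is a uniform limit of sums of an affine
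function and of positive multiples of functions $(x-t)_+$. This proves assertion 3.

\subsubsection{Lower bound of $m_1+\dots+m_k$}

Write $S=\{x_1>\dots>x_n\}$ and $\ell_i=\log x_i$, and let $\mu_{il}$ be the
probability that $x_i$ and $x_l$ are paired. The eigenvalues of a configuration can
be indexed by $1,\dots,n$. The one with index $i$ has logarithmic modulus $\ell_i$
if $x_i$ is unpaired, and $(\ell_i+\ell_l)/2$ if $x_i$ is paired with $x_l$. Keeping
those with index at most $k$, we get
\[
\E_S\log(\rho_1\cdots\rho_k)\geq\sum_{i\leq k}\ell_i
-\frac12\sum_{i\leq k<l}\mu_{il}\,(\ell_i-\ell_l).
\]
We write $\ell_i-\ell_l$ as the sum of the gaps $\ell_j-\ell_{j+1}$ for $i\leq j<l$.
Lemma \ref{melange}, with $p=\min(j,k)$ and $q=n-\max(j,k)$, gives
\[
\sum_{i\leq k<l}\mu_{il}\,(\ell_i-\ell_l)
\leq\sum_{j=1}^{n-1}(\ell_j-\ell_{j+1})\Bigl(\min(j,k)-\frac{jk}n\Bigr)
=\sum_{i\leq k}\ell_i-\frac kn\sum_{i\leq n}\ell_i .
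\]
Moreover $\sum_{i\leq k}\ell_i\geq\log(\xi_1\cdots\xi_k)$ for every ordering, and
$\sum_{i\leq n}\ell_i=\log|\det X|$. We average over $S$ and pass to the limit. For
every $A$ in $GL_n(\R)$, we obtain
\[
m_1+\dots+m_k\geq\frac12\,(r_1+\dots+r_k)+\frac k{2n}\log|\det A| .
\]
This contains assertion 4, and completes the proof of Theorem \ref{thDeux}.

\begin{thebibliography}{BPSW}

\bibitem[AB]{AB} A. Avila and J. Bochi, \textit{A formula with some applications to
the theory of Lyapunov exponents}, Israel J. Math. \textbf{131} (2002), 125--137.

\bibitem[ACSS]{ACSS} D. Armentano, G. Chinta, S. Sahi and M. Shub, \textit{Random
and mean Lyapunov exponents for $GL_n(\R)$}, Ergodic Theory Dynam. Systems
\textbf{44} (2024), 2063--2079.

\bibitem[BPSW]{BPSW} K. Burns, C. Pugh, M. Shub and A. Wilkinson, \textit{Recent
results about stable ergodicity}, in Smooth ergodic theory and its applications,
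Proc. Sympos. Pure Math. \textbf{69}, Amer. Math. Soc., 2001, 327--366.

\bibitem[DS]{DS} J.-P. Dedieu and M. Shub, \textit{On random and mean exponents for
unitarily invariant probability measures on $GL_n(\mathbb C)$}, Ast\'erisque
\textbf{287} (2003), 1--18.

\bibitem[Ed]{Ed} A. Edelman, \textit{The probability that a random real Gaussian
matrix has $k$ real eigenvalues, related distributions, and the circular law},
J. Multivariate Anal. \textbf{60} (1997), 203--232.

\bibitem[FI]{FI} P. J. Forrester and J. R. Ipsen, \textit{Real eigenvalue statistics
for products of asymmetric real Gaussian matrices}, Linear Algebra Appl.
\textbf{510} (2016), 259--290.

\bibitem[Gr]{Gr} J. Grivaux, \textit{Tian's invariant of the Grassmann manifold},
arXiv:1611.05263.

\bibitem[He]{He} M. R. Herman, \textit{Une m\'ethode pour minorer les exposants de
Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme
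d'Arnold et de Moser sur le tore de dimension $2$}, Comment. Math. Helv.
\textbf{58} (1983), 453--502.

\bibitem[KK]{KK} M. Kieburg and H. K\"osters, \textit{Exact relation between
singular value and eigenvalue statistics}, Random Matrices Theory Appl. \textbf{5}
(2016), 1650015.

\bibitem[LSSW]{LSSW} F. Ledrappier, M. Shub, C. Sim\'o and A. Wilkinson,
\textit{Random versus deterministic exponents in a rich family of diffeomorphisms},
J. Statist. Phys. \textbf{113} (2003), 85--149.

\bibitem[Ne]{Ne} C. M. Newman, \textit{The distribution of Lyapunov exponents: exact
results for random matrices}, Comm. Math. Phys. \textbf{103} (1986), 121--126.

\bibitem[Ri]{Ri} I. Rivin, \textit{On some mean matrix inequalities of dynamical
interest}, Comm. Math. Phys. \textbf{254} (2005), 651--658.

\bibitem[Se]{Se} A. Selberg, \textit{Harmonic analysis and discontinuous groups in
weakly symmetric Riemannian spaces with applications to Dirichlet series}, J. Indian
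Math. Soc. \textbf{20} (1956), 47--87.

\end{thebibliography}
\end{document}
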